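\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\lip}{\mathrm{lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Long time dynamics of wave and Schr\"odinger equations\\ on integrable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quasi-periodically forced nonlinear wave equations, and linear Schr\"odinger equations with a time dependent potential, on closed surfaces whose geodesic flow has a nondegenerate first integral of degree one or two. Generic surfaces of revolution and Liouville tori are examples. Hyperbolic closed geodesics are allowed, and no analyticity, twist or convexity is assumed. The metric and its integral span a pencil of metrics. For almost every metric of the pencil near the given one, we construct quasi-periodic solutions of the wave equation with any number of frequencies, and we prove that Sobolev norms grow at most like $t^\epsilon$ for the Schr\"odinger equation.

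The proofs use no formula, exact or asymptotic, for individual eigenvalues. The arithmetic separation of singular sites is replaced by counting. An estimate of Kakeya type shows that straight chains of singular sites are short, and for almost all parameters every chain is planar and turns only a few times.
\end{abstract}

\section{Introduction}

Two basic questions about a Hamiltonian PDE on a compact manifold are how fast Sobolev norms can grow and whether quasi-periodic solutions exist. Both depend on near resonances among the eigenvalues of the Laplacian. In dimension at least two, quasi-periodic solutions have been constructed on the standard torus \cite{Bou98,Bou05,EK,BB12,BB13}, on spheres \cite{GP}, on Lie groups and homogeneous spaces \cite{BCP} and, by Berti and Maspero \cite{BM}, on every flat torus. In all these cases the eigenvalues are the values of a quadratic polynomial on a lattice, and the proofs rely on this fact.

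This paper treats surfaces without such a structure. Let $(M,g_0)$ be a smooth closed connected Riemannian surface. Let $\kappa(x,\xi)$ be a smooth first integral of its geodesic flow which is either a linear or a quadratic form in $\xi\in T_x^*M$.

\begin{definition}
The integral $\kappa$ is \emph{nondegenerate} if its restriction to the unit cotangent bundle $S^*M$ has a Hessian of rank two at each critical point.
\end{definition}

Rank two is the largest possible, because $\kappa$ is constant along the flow. We assume throughout that $\kappa$ is nondegenerate. We consider the pencil of metrics $g_\alpha$ with dual norms
\begin{equation}\label{pencil}
|\xi|_\alpha^2:=|\xi|_0^2+\alpha\kappa^2\quad\text{(linear case)},\qquad
|\xi|_\alpha^2:=|\xi|_0^2+\alpha\kappa\quad\text{(quadratic case)},
\end{equation}
where $|\alpha|\le\alpha_0$, and $\alpha_0=\alpha_0(g_0,\kappa)>0$ is fixed below. There are two main examples.
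\begin{itemize}
\item \emph{Spheres and tori of revolution} $ds^2+F(s)^2dy^2$, where $F$ has nondegenerate critical points. The integral $\kappa=\xi_y$ equals $F(s)\cos\psi$ on $S^*M$, with $\psi$ an angle in the fibre, and has no critical point over the poles. The metric $g_\alpha$ has profile $F/\sqrt{1+\alpha F^2}$.
\item \emph{Liouville tori} $(F_1(x_1)+F_2(x_2))(dx_1^2+dx_2^2)$, where $F_1,F_2$ are Morse functions. On $S^*M$ one has $\kappa=F_2\cos^2\psi-F_1\sin^2\psi$. The metric $g_\alpha$ is again a Liouville metric.
\end{itemize}
Each interior local minimum of $F$, $F_1$ or $F_2$ carries a hyperbolic closed geodesic.

Denoting by $\Delta_\alpha$ the Laplacian of $g_\alpha$, we study the equations
\begin{align}
&\im\partial_t\psi=-\Delta_\alpha\psi+V(t,x)\psi,\label{sch}\\
&u_{tt}-\Delta_\alpha u+m(x)u=\e f(\omega t,x,u),\qquad \omega\in\R^n.\label{NLW}
\end{align}
For almost every $\alpha$ we prove a $t^\epsilon$ bound for \eqref{sch} in Theorem \ref{thm:growth}. Our main result, Theorem \ref{thm:qp}, gives quasi-periodic solutions of \eqref{NLW} for almost every $\alpha$ and every $n$.

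\smallskip
Both proofs are carried out on the joint spectrum of two commuting operators. Let $\Lambda:=(1-\Delta_0)^{1/2}$. In the linear case $\kappa=\xi(X)$ for a Killing field $X$, and we put $Q:=-\im X$ and $P:=Q^2$. In the quadratic case $\kappa=\mathsf K^{ab}\xi_a\xi_b$ for a Killing tensor $\mathsf K$, and we put $P:=-\nabla_a\mathsf K^{ab}\nabla_b$ and $Q:=P\Lambda^{-1}$. By Carter's theorem \cite{Car}, this $P$ commutes with $\Delta_0$ whenever $\mathsf K$ commutes with the Ricci tensor, which is automatic on a surface. In both cases $Q$ is a self-adjoint pseudodifferential operator of order one, it commutes with $\Lambda$, and its principal symbol equals $\kappa$ on $S^*M$.

Fix an orthonormal basis of joint eigenfunctions, indexed by a set of \emph{levels} $j$. Let $\lambda_j,q_j,p_j$ be the eigenvalues of $\Lambda,Q,P$. Then $|q_j|\le C_0\lambda_j$, and $p_j$ equals $q_j^2$ or $q_j\lambda_j$. The operator $A_\alpha:=\Lambda^2+\alpha P$ has eigenvalues
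\begin{equation}\label{nu}
\nu_j^2=\lambda_j^2+\alpha p_j,\qquad \nu_j>0 .
\end{equation}
We fix $\alpha_0$ so small that \eqref{pencil} is positive definite and that $\nu$, as a homogeneous function of $(\lambda,q)$ on the cone $|q|\le C_0\lambda$, satisfies $\lambda/2\le\nu\le2\lambda$, $\partial_\lambda\nu\ge1/2$ and $|\partial_q\nu|\le1$. In particular
\begin{equation}\label{lamnu}
|\lambda_j-\lambda_k|\le2|\nu_j-\nu_k|+2|q_j-q_k| .
\end{equation}
Let $w^2$ be the density of the area of $g_\alpha$ with respect to that of $g_0$. The operators $-w\Delta_\alpha w^{-1}$ and $A_\alpha$ are real, are symmetric on $L^2(M,g_0)$ and have the same principal symbol. Hence they differ by a smooth real potential. After multiplying the unknown by $w$, we may therefore work with $A_\alpha$.

\smallskip
The singular sites of the wave operator are the pairs $(\ell,j)$, $\ell\in\Z^n$, for which $(\theta+\omega\cdot\ell)^2-\nu_j^2$ is bounded. One must show that they do not form long chains. On a flat torus they lie near a quadratic cone, and chains are controlled by the nondegeneracy of a bilinear form \cite{Bou05,BB12,BM}. Here our only information on the pairs $(\lambda_j,q_j)$ is that a unit square at distance $N$ from the origin contains $O(\log N)$ of them.

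The argument, with small powers of $N$ ignored, runs as follows. There are $N^2$ levels of size $N$. A step of a chain in a direction $e\in\Z^n$ confines $\omega\cdot e$ to a set of measure $1/N$. Thus about $N$ levels allow a step, and about one level allows a turn. Three independent directions would be impossible if the turns were close to each other. However, two turns may be joined by a long straight piece, along which no new parameter is available. A double counting argument, modelled on C\'ordoba's proof of the planar Kakeya estimate \cite{Cor}, shows that a straight piece has at most $N^{0.9}$ sites. This is enough to force every chain into a rational plane, where a Diophantine condition prevents it from turning twice at the same level. The parameter $\alpha$ plays the role of $\omega\cdot e$ for the steps which leave $\ell$ unchanged.

\smallskip
The method has limits. It does not decide whether a given metric, such as that of an ellipsoid, is exceptional. It says nothing about surfaces without a first integral, about the nonlinear Schr\"odinger equation, or about linear stability.

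\subsection{Growth of Sobolev norms for the linear Schr\"odinger equation}

\begin{theorem}[Growth of Sobolev norms]\label{thm:growth}
For almost every $\alpha\in[-\alpha_0,\alpha_0]$ the following holds. Let $V\in C^\infty(\R\times M,\R)$ be bounded together with all its derivatives. For all $s,\epsilon>0$ there is $C$ such that the solutions of \eqref{sch} satisfy
\[
\|\psi(t)\|_{H^s}\le C(1+|t|)^\epsilon\|\psi(0)\|_{H^s},\qquad t\in\R .
\]
\end{theorem}

This bound is due to Bourgain \cite{Bou99} on the standard torus, to Delort \cite{Del} on Zoll manifolds and to Berti and Maspero \cite{BM} on flat tori; see \cite{BLM} for unbounded perturbations. The closest earlier result is that of Bambusi and Langella \cite{BL}. It covers systems with global quantum actions and a steep Hamiltonian, including a class of surfaces of revolution, and the existence of global actions excludes hyperbolic closed geodesics. Our proof combines Delort's normal form with the clustering Theorem \ref{thm:cluster}. For the cubic equation on the square torus, unbounded orbits were recently constructed by Chen \cite{Ch1}, who has also announced that the $t^\epsilon$ bound fails \cite{Ch2}.

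\subsection{Quasi-periodic solutions for the nonlinear wave equation}

A solution $u(\omega t,x)$ of \eqref{NLW} corresponds to a real function on $\T^n\times M$ such that
\begin{equation}\label{NLWb}
(\omega\cdot\partial_\varphi)^2u-\Delta_\alpha u+m(x)u=\e f(\varphi,x,u).
\end{equation}

\begin{theorem}[Quasi-periodic solutions]\label{thm:qp}
For almost every $\alpha\in[-\alpha_0,\alpha_0]$ the following holds. Let $n\ge1$, let $m\in C^\infty(M,\R)$ be such that $-\Delta_\alpha+m>0$, and let $f\in C^\infty(\T^n\times M\times\R,\R)$. For all $s,\varrho>0$ there is $\e_0>0$ such that, for $0\le\e<\e_0$, there are a Borel set $\cC_\e\subset[1,2]^n$ and a Lipschitz map $u_\e:\cC_\e\to H^s(\T^n\times M,\R)$ with
\[
\meas(\cC_\e)\ge1-\varrho,\qquad \sup_{\omega\in\cC_\e}\|u_\e(\omega)\|_{H^s}\le\varrho,
\]
and $u_\e(\omega)$ solves \eqref{NLWb} for each $\omega\in\cC_\e$.
\end{theorem}

The exceptional set of $\alpha$ does not depend on $n$, $m$ or $f$. Neither $m$ nor $f$ has to share a symmetry of the metric. We know of no earlier published theorem of this kind for a wave equation on a surface with a hyperbolic closed geodesic. Stability over polynomially long times is known on integrable manifolds \cite{BFLM} and, for Klein--Gordon equations, on arbitrary ones \cite{BBGI}.

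The abstract theorem of Berti, Corsi and Procesi \cite{BCP}, which is used in \cite{BM}, requires a bound on the length of a chain that does not depend on its position. Our bound, Proposition \ref{prop:sep}, is only sublinear in the frequency. We show in Appendix \ref{app} that this suffices. The appendix follows the multiscale method of Bourgain \cite{Bou05} in the Sobolev form of Berti and Bolle \cite{BB12,BB13}, from whom we also take the eigenvalue variation argument.

\section{Growth of Sobolev norms}

Theorem \ref{thm:growth} rests on the following two facts about the joint spectrum.

\begin{theorem}[Clustering of the eigenvalues]\label{thm:cluster}
There is $\delta_0>0$ such that, for almost every $\alpha$, the levels can be partitioned into finite classes with these properties:
\begin{itemize}
\item[(1)] $\nu_j\le C(\alpha)\nu_k$ whenever $j,k$ are in the same class;
\item[(2)] $|\nu_j^2-\nu_k^2|+|q_j-q_k|>(\nu_j+\nu_k)^{\delta_0}$ whenever $j,k$ are in different classes.
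\end{itemize}
\end{theorem}

\begin{lemma}[Levels in a unit square]\label{lem:cell}
For all $\lambda\ge0$ and $c\in\R$,
\[
\#\{j:\ |\lambda_j-\lambda|\le1,\ |q_j-c|\le1\}\le C\log(2+\lambda).
\]
\end{lemma}

They are proved in the next two subsections. We first use them to run the argument of \cite{Del}.

\paragraph{Proof of Theorem \ref{thm:growth}.}
Let $\cA^\mu$ be the space of time dependent operators whose matrix elements satisfy
\[
|\partial_t^hB_{jk}(t)|\le C_{h,S,\epsilon}(\nu_j+\nu_k)^{\mu+\epsilon}\big(1+|\lambda_j-\lambda_k|+|q_j-q_k|\big)^{-S}
\]
for all $h,S\in\mathbb N$ and $\epsilon>0$. By Lemma \ref{lem:cell} and Schur's test, $\cA^\mu\cA^{\mu'}\subset\cA^{\mu+\mu'}$, and the elements of $\cA^\mu$ map $H^s$ to $H^{s-\mu-\epsilon}$. A potential as in the theorem belongs to $\cA^0$, because its iterated commutators with $\Lambda$ and with $Q$ have order zero.

Fix $s$. Consider a self-adjoint Hamiltonian $H=A_\alpha+Z+B+E$. Here $Z\in\cA^0$ is self-adjoint and block diagonal with respect to the classes, $B\in\cA^\mu$ is self-adjoint with $\mu\le0$, and $E:L^2\to H^s$ is bounded uniformly in time. Equation \eqref{sch} has this form with $Z=E=0$ and $\mu=0$. Put
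\[
Y_{jk}:=\frac{\im B_{jk}}{\nu_k^2-\nu_j^2}
\]
if $j,k$ are in different classes and $|\nu_j^2-\nu_k^2|\ge\frac12(\nu_j+\nu_k)^{\delta_0}$, and $Y_{jk}:=0$ otherwise. Then $Y\in\cA^{\mu-\delta_0}$ is self-adjoint. By property (2), the entries of $\im[Y,A_\alpha]+B$ between different classes vanish unless $|q_j-q_k|\ge\frac12(\nu_j+\nu_k)^{\delta_0}$. These entries therefore form an element of $\bigcap_{\mu'}\cA^{\mu'}$.

The unitary substitution $\psi=e^{-\im Y}\phi$ is bounded on every Sobolev space. It replaces $H$ by
\[
e^{\im Y}He^{-\im Y}-\int_0^1e^{\im rY}\dot Ye^{-\im rY}dr .
\]
Expand in iterated commutators, to an order so high that the remainder maps $L^2$ to $H^s$. The result has the same form as $H$, with $\mu-\delta_0$ in place of $\mu$. After finitely many steps $B$ can be absorbed into $E$.

Let $D$ act on each class as multiplication by the largest $\nu_j$ in that class. It commutes with $A_\alpha+Z$, and $\|D^s\cdot\|_{L^2}$ is equivalent to the $H^s$ norm by property (1). Hence $|\frac d{dt}\|D^s\phi\|_{L^2}|\le C\|\phi\|_{L^2}$. So the propagator of \eqref{sch} has norm at most $C_s(1+|t|)$ on $H^s$, for every $s$. Interpolation with the conserved $L^2$ norm gives the theorem. \hfill$\Box$

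\subsection{Proof of Lemma \ref{lem:cell}}

We use the trace of the joint propagator for short times, as in \cite{CdV,TZ}. We may assume $\lambda\ge2$ and $|c|\le C\lambda$. Choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]$ and with $\widehat\chi$ supported in a small neighbourhood of $0$. The number to be estimated is at most
\[
\mathcal T:=\operatorname{tr}\chi(\Lambda-\lambda)\chi(Q-c)
=\frac1{4\pi^2}\int\widehat\chi(t_1)\widehat\chi(t_2)\,e^{-\im(t_1\lambda+t_2c)}\operatorname{tr}e^{\im(t_1\Lambda+t_2Q)}\,dt .
\]
For small $t$ we use the geometric optics parametrix (see \cite{Sog}). In local charts, and up to a kernel smooth in all variables, $e^{\im(t_1\Lambda+t_2Q)}$ has kernel $\int e^{\im(\phi(t,x,\xi)-y\cdot\xi)}a\,d\xi$. The symbol $a$ has order zero, and $\phi$ is homogeneous of degree one in $\xi$. For $z=(x,\xi)\in S^*M$ one has
\[
\Psi(t,z):=\phi(t,x,\xi)-x\cdot\xi=t_1+t_2\kappa(z)+O(|t|^2).
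\]
In polar coordinates, with $|\xi|_0=\lambda r$, the trace is a finite sum of integrals
\[
\lambda^2\int e^{\im\lambda(r\Psi(t,z)-t_1)-\im t_2c}\,\widehat\chi(t_1)\widehat\chi(t_2)\,a\,r\,dt_1\,dr\,dt_2\,dz,
\]
up to an error $O(1)$. Integration by parts in $t_1$ restricts $r$ to $[1/2,2]$, again up to $O(1)$.

For fixed $(t_2,z)$ the phase has exactly one critical point in $(t_1,r)$. Its Hessian determinant there is $-(\partial_{t_1}\Psi)^2$, which is close to $-1$. At this point $\Psi=0$, that is $t_1=-t_2\kappa_{t_2}(z)$, where $\kappa_{t_2}(z)$ is smooth in $(t_2,z)$ and $\kappa_0=\kappa$. Stationary phase gives
\[
\mathcal T=\lambda\int e^{-\im t_2c}\int_{S^*M}e^{\im\lambda t_2\kappa_{t_2}(z)}\,\widetilde a(\lambda,t_2,z)\,dz\,dt_2+O(1),
\]
where $\widetilde a$ is supported near $t_2=0$ and has $z$-derivatives bounded uniformly in $\lambda$.

Near each point of $S^*M$, either $d\kappa\neq0$, or the Hessian of $\kappa$ in two suitable coordinates is invertible. The same holds for $\kappa_{t_2}$ when $t_2$ is small. Integration by parts in the first case, and stationary phase in two variables in the second, bound the inner integral by $C(1+\lambda|t_2|)^{-1}$. Hence $\mathcal T\le C\log\lambda$. \hfill$\Box$

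\subsection{Proof of Theorem \ref{thm:cluster}}\label{sec:not}

The following notation is also used in Section \ref{sec:wave}. In this subsection one may take $n=1$. For a large power of two $N$ put
\[
\Gamma:=N^\delta,\qquad \eta:=\Gamma/N,\qquad J_N:=\{j:\ N/8\le\lambda_j\le8N\}.
\]
By Weyl's law $\#J_N\le CN^2$. We write $X\lessapprox Y$ if $X\le\Gamma^CY$ for all large $N$, with $C$ depending only on $n$. Finitely many such factors occur. We fix $\delta=\delta(n)\le10^{-4}$ so that all of them are at most $N^{1/1000}$.

Two levels of $J_N$ are \emph{neighbours} if $|\lambda_j-\lambda_k|+|q_j-q_k|\le\Gamma^2$. This notion does not involve $\alpha$. By Lemma \ref{lem:cell} each level has $\lessapprox1$ neighbours. From \eqref{nu} we get, for $j,k\in J_N$,
\begin{equation}\label{lamp}
|\lambda_j-\lambda_k|\le C\big(|\nu_j-\nu_k|+N^{-1}|p_j-p_k|\big).
\end{equation}
In the quadratic case $q_j=p_j/\lambda_j$, so that $|q_j-q_k|$ obeys the same bound.

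\begin{lemma}\label{lem:close}
Let $Z_0(\alpha)$ be the set of $j\in J_N$ for which some $k\in J_N$ satisfies
\begin{equation}\label{close}
1\le|q_j-q_k|\le2\Gamma,\qquad|\nu_j-\nu_k|\le\Gamma^3/N .
\end{equation}
Then $\int_{-\alpha_0}^{\alpha_0}\#Z_0(\alpha)\,d\alpha\lessapprox N$.
\end{lemma}

\begin{proof}
Suppose that \eqref{close} holds for some $\alpha$. By \eqref{lamnu}, $j$ and $k$ are neighbours. Moreover $|\nu_j^2-\nu_k^2|\le C\Gamma^3$, and $\nu_j^2-\nu_k^2$ is an affine function of $\alpha$ with slope $p_j-p_k$.

In the quadratic case the remark after \eqref{lamp} gives $|p_j-p_k|\ge N/C$. In the linear case $|p_j-p_k|\ge|q_j+q_k|\ge|q_j|$ as soon as $|q_j|\ge2\Gamma$. In all cases \eqref{close} holds on a set of $\alpha$ of measure $\lessapprox(1+|q_j|)^{-1}$. Finally $\sum_{j\in J_N}(1+|q_j|)^{-1}\le CN\log^2N$ by Lemma \ref{lem:cell}.
\end{proof}

By the Borel--Cantelli lemma, almost every $\alpha$ satisfies $\#Z_0(\alpha)\le N^{3/2}$ for all large $N$. Fix such an $\alpha$ and put $\delta_0:=\delta/2$. Join two levels when the inequality in (2) fails, and take the connected components as classes. Then (2) holds.

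Suppose that a class contains a level with $\nu\le N$ and a level with $\nu\ge2N$, for a large $N$. It then contains a path of distinct levels of $J_N$ along which $\nu^2$ increases by at least $3N^2$. Each step changes $\nu^2$ and $q$ by at most $C\Gamma^{1/2}$, so the path has at least $N^2/\Gamma$ levels.

Let $j$ be one of them, not among the last $\log^2N$. The next $\log^2N$ levels $k$ satisfy $|\nu_k-\nu_j|\le\eta$. By \eqref{lamnu} and Lemma \ref{lem:cell}, they cannot all satisfy $|q_k-q_j|<1$. The first one that does not shows that $j\in Z_0(\alpha)$. This contradicts $\#Z_0(\alpha)\le N^{3/2}$. Hence the classes are finite and satisfy (1). \hfill$\Box$

\section{Quasi-periodic solutions of the wave equation}\label{sec:wave}

We keep the notation of Section \ref{sec:not}, and write $|\cdot|$ for the supremum norm of a vector.

\begin{definition}[$N$-chain]
An \emph{$N$-chain} is a finite sequence of sites $(\ell_i,j_i)\in\Z^n\times J_N$ such that, for some $\theta\in\R$ and all $i$,
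\[
|\theta+\omega\cdot\ell_i-\nu_{j_i}|\le\eta,\qquad|\ell_{i+1}-\ell_i|\le\Gamma,\qquad|q_{j_{i+1}}-q_{j_i}|\le\Gamma .
\]
\end{definition}

\begin{proposition}[Separation of singular sites]\label{prop:sep}
For almost every $(\alpha,\omega)\in[-\alpha_0,\alpha_0]\times[1,2]^n$ there is $N_0$ such that, for every power of two $N\ge N_0$, an $N$-chain of distinct sites has at most $2N^{0.91}$ elements. Consequently any two sites $(\ell,j)$, $(\ell',j')$ of an $N$-chain satisfy
\begin{equation}\label{diam}
|\ell-\ell'|+|q_j-q_{j'}|\le N^{0.92}.
\end{equation}
\end{proposition}

Before proving it, we deduce the main theorem.

\paragraph{Proof of Theorem \ref{thm:qp}.}
By Fubini's theorem, for almost every $\alpha$ the conclusion of Proposition \ref{prop:sep} holds for every $n$ and almost every $\omega$. Fix such an $\alpha$. Let $\Omega(N_0)$ be the Borel set of $\omega\in[1,2]^n$ such that
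\begin{equation}\label{Omega}
\text{\eqref{diam} holds for all powers of two } N\ge N_0,\qquad|\omega\cdot\ell|\ge N_0^{-1}|\ell|^{-n}\quad\forall\ell\in\Z^n\setminus\{0\}.
\end{equation}
Its measure tends to $1$ as $N_0\to\infty$. After multiplying $u$ by $w$ and renaming $f$, equation \eqref{NLWb} becomes
\begin{equation}\label{F}
\mathcal F(u):=(\omega\cdot\partial_\varphi)^2u+Au-\e f(\varphi,x,u)=0,\qquad A:=A_\alpha+b(x)\ge a_0>0,
\end{equation}
with $b$ smooth and real. Theorem \ref{thm:NM}, applied with $N_0$ large, gives the result. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:sep}}

Call $e\in\Z^n$ \emph{short} if $|e|\le\Gamma$. For a short $e$, a level $j\in J_N$ is \emph{$e$-linked} if some $k\in J_N$ satisfies
\begin{equation}\label{link}
|\nu_k-\nu_j-\omega\cdot e|\le4\eta,\qquad|q_k-q_j|\le2\Gamma,\qquad\text{and }|q_k-q_j|\ge1\text{ if }e=0 .
\end{equation}
Such a $k$ is a neighbour of $j$, by \eqref{lamnu}. Therefore, for fixed $\alpha$, $j$ and $e\ne0$,
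\begin{equation}\label{cost}
j\text{ is $e$-linked only if $\omega\cdot e$ lies in a fixed set of measure }\lessapprox1/N .
\end{equation}

Let $e$ be short and primitive. We define two sets of levels.
\begin{itemize}
\item $Z_e$ consists of the levels which are $te$-linked for some short multiple $te$ with $t\in\Z$. The value $t=0$ is included.
\item $K_e(j)$ consists of the levels reached by the $N$-chains which start at $(0,j)$ and have all $\ell_i\in\Z e$.
\end{itemize}
These sets depend on the parameters only through $\alpha$ and $y:=\omega\cdot e$. We regard them as functions on the rectangle $|\alpha|\le\alpha_0$, $|y|\le2n|e|$. Using Lemma \ref{lem:close} for $t=0$, and counting neighbours for $t\neq0$, we get
\begin{equation}\label{Ze}
\iint\#Z_e\,d\alpha\,dy\lessapprox N .
\end{equation}
This remains true if $4\eta$ is replaced by $\Gamma^3/N$ in \eqref{link}.

\begin{lemma}\label{lem:exit}
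Let $(\ell_i,j_i)_{i\ge0}$ be a sequence in $\Z^n\times J_N$ whose steps satisfy $\ell_{i+1}-\ell_i\in\Z e$, $|\ell_{i+1}-\ell_i|\le\Gamma$ and $|q_{j_{i+1}}-q_{j_i}|\le\Gamma$. Assume that $|\nu_{j_i}-\nu_{j_0}-\omega\cdot(\ell_i-\ell_0)|\le4\eta$ for all $i$. If some $\ell_i$ differs from $\ell_0$, or some $j_i$ is not a neighbour of $j_0$, then $j_0\in Z_e$.
\end{lemma}

\begin{proof}
By the assumption and \eqref{lamnu}, there is a first $i$ such that $\ell_i\ne\ell_0$ or $|q_{j_i}-q_{j_0}|\ge1$. For this $i$ the vector $\ell_i-\ell_0$ is short and $|q_{j_i}-q_{j_0}|\le\Gamma+1$. Thus $j_0$ is $(\ell_i-\ell_0)$-linked.
\end{proof}

By itself, \eqref{Ze} would allow a straight chain with $N$ sites. The next lemma gains a power of $N$.

\begin{lemma}[Straight chains]\label{lem:kak}
Let $e$ be short and primitive. The set of $(\alpha,y)$ such that $|y|\ge\Gamma^{-n-1}$ and $\#K_e(j)>N^{0.9}$ for some $j$ has measure $\lessapprox N^{-0.01}$.
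\end{lemma}

Its proof is given in Section \ref{sec:kak}. Call $j$ a \emph{corner} if $j\in Z_e$ and $j$ is $e'$-linked, for some linearly independent short vectors $e,e'$ with $e$ primitive. We discard the parameters $(\alpha,\omega)$ for which one of the following events occurs.
\begin{itemize}
\item[(E1)] $|\omega\cdot e|<\Gamma^{-n-1}$ for some short $e\ne0$.
\item[(E2)] $\#K_e(j)>N^{0.9}$ for some $e$ and $j$.
\item[(E3)] There are more than $N^{0.01}$ corners.
\item[(E4)] There are linearly independent short vectors $e',e,e''$, with $e$ primitive, and an $e'$-linked level $j\in Z_e$, such that $\#K_e(j)\le N^{0.9}$ and $K_e(j)$ contains an $e''$-linked level.
\item[(E5)] $|\omega\cdot\ell|\le2\eta$ for some $\ell\in\Z^n$ with $0<|\ell|\le N^{0.92}$ which lies in the real span of two short vectors.
\end{itemize}

\noindent\underline{Measure of the events.}
There are $\lessapprox1$ short vectors. If $e_1,\dots,e_h\in\Z^n$ are linearly independent, their matrix has an $h\times h$ minor of modulus at least $1$. Hence the image of Lebesgue measure on $[1,2]^n$ under $\omega\mapsto(\omega\cdot e_1,\dots,\omega\cdot e_h)$ has density at most $1$. We may therefore integrate in these quantities as independent variables.

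Event (E1) has measure at most $C/\Gamma$. Outside (E1), event (E2) has measure $\lessapprox N^{-0.01}$ by Lemma \ref{lem:kak}.

For (E3), integrate first in $\omega\cdot e'$ using \eqref{cost}, and then in $(\alpha,\omega\cdot e)$ using \eqref{Ze}. The integral of the number of corners is $\lessapprox1$. So (E3) has measure $\lessapprox N^{-0.01}$.

For (E4), fix $(\alpha,\omega\cdot e)$. This determines $Z_e$ and all the sets $K_e(j)$. For each $j\in Z_e$ with $\#K_e(j)\le N^{0.9}$, property \eqref{cost} confines $\omega\cdot e'$ to a set of measure $\lessapprox N^{-1}$, and $\omega\cdot e''$ to a set of measure $\lessapprox N^{-0.1}$. By \eqref{Ze}, event (E4) has measure $\lessapprox N^{-0.1}$.

For (E5), each $\ell$ excludes a set of measure at most $4\eta/|\ell|$. A plane contains at most $Ct^2$ integer vectors with $|\ell|\le t$, for $t\geq 1$. So (E5) has measure $\lessapprox N^{-0.08}$.

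These bounds are summable over the powers of two. For almost every $(\alpha,\omega)$, none of the five events occurs when $N$ is large.

\smallskip
\noindent\underline{Chains are planar.}
Consider an $N$-chain of distinct sites. Ignore the steps with $\ell_{i+1}=\ell_i$, and group the others into maximal \emph{runs} of consecutive parallel steps. Call \emph{turning site} the endpoint of the last step of a run which is followed by another run.

Let $(\ell,j)$ be a turning site, reached by the step $-e'$, and let $e$ be the primitive direction of the next run. Then $j$ is $e'$-linked, and $j\in Z_e$ by Lemma \ref{lem:exit}. So $j$ is a corner.

If there is a further run, its first step $e''$ starts from a level of $K_e(j)$, and this level is $e''$-linked. Since (E2) and (E4) do not occur, $e''$ lies in the plane spanned by $e'$ and $e$. By induction all steps of the chain lie in the span of two short vectors.

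\smallskip
\noindent\underline{Chains turn rarely.}
The turning sites cut the chain into straight pieces. Since (E1) does not occur, two distinct sites of one piece have distinct levels. Since (E2) does not occur, each piece has at most $N^{0.9}$ sites.

Suppose there are more than $N^{0.01}$ turning sites. Since (E3) does not occur, two of the first $\lfloor N^{0.01}\rfloor+1$ of them have the same level. Call them $(\ell,j)$ and $(\ell',j)$. Then
\[
0<|\ell-\ell'|\le\Gamma N^{0.91},\qquad|\omega\cdot(\ell-\ell')|\le2\eta,
\]
and $\ell-\ell'$ lies in the span of two short vectors. This is event (E5), a contradiction.

The chain thus has at most $(N^{0.01}+1)N^{0.9}\le2N^{0.91}$ sites. Estimate \eqref{diam} follows by erasing the loops of an arbitrary chain. \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:kak}}\label{sec:kak}

Put $\zeta_k:=\partial_\alpha\nu_k=p_k/(2\nu_k)$. This is a smooth homogeneous function of degree one of $(\lambda_k,q_k)$. Hence $|\zeta_k|+|\partial_\alpha\zeta_k|\le CN$ on $J_N$, and $|\zeta_k-\zeta_j|\le C\Gamma^2$ for neighbours.

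\smallskip
\noindent\underline{Freezing the linked levels.}
Tile the region $|\alpha|\le\alpha_0$, $\Gamma^{-n-1}\le|y|\le2n|e|$ by rectangles $B$ with sides between $1/(2N)$ and $1/N$. Let $Z(B)$ be the union of the sets $Z_e$ over all points of $B$.

For neighbours $j,k$ and $|t|\le\Gamma$, the quantity $\nu_k-\nu_j-ty$ varies by at most $C\Gamma^2/N$ on $B$. So a level of $Z(B)$ is linked at every point of $B$, if $4\eta$ is replaced by $\Gamma^3/N$. By \eqref{Ze}, the rectangles with $\#Z(B)>N^{1.01}$ have total measure $\lessapprox N^{-0.01}$. We discard them and fix one of the others.

\smallskip
\noindent\underline{Few resonances on average.}
Say that $(k,k',t)\in Z(B)^2\times\Z$ is a \emph{transversal resonance} at $(\alpha,y)\in B$ if
\begin{equation}\label{trans}
|\nu_k-\nu_{k'}-ty|\le4\eta,\qquad\max\big(|t|,|\zeta_k-\zeta_{k'}|\big)\ge N^{1/4}.
\end{equation}
The quotient $(\nu_k-\nu_{k'})/y$ varies by $\lessapprox1$ on $B$. Thus for given $k,k'$ only $\lessapprox1$ values of $t$ occur on $B$.

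Suppose that \eqref{trans} holds at some point of $B$. Since $\zeta_k-\zeta_{k'}$ varies by $O(1)$ on $B$, one of the two partial derivatives of $\nu_k-\nu_{k'}-ty$ has modulus at least $\frac12N^{1/4}$ throughout $B$. So \eqref{trans} holds on a fraction $\lessapprox N^{-1/4}$ of $B$. The mean over $B$ of the number of transversal resonances is therefore
\begin{equation}\label{mean}
\lessapprox N^{2.02-0.25}=N^{1.77}.
\end{equation}

\smallskip
\noindent\underline{A large set $K_e(j)$ produces many resonances.}
Suppose that $K:=K_e(j)$ has more than $N^{0.9}$ elements at some point of $B$. For each $k\in K$ choose a chain from $(0,j)$ to a site $(t_ke,k)$ as in the definition of $K$. Every site $(te,i)$ of these chains satisfies $|\nu_i-\nu_j-ty|\le2\eta$.

Given $k\in K$, some $k'\in K$ is not a neighbour of $k$. Go back along the chosen chain from $k$ to $j$, and then forward to $k'$. Lemma \ref{lem:exit} applies to this sequence and gives $k\in Z_e$. Hence $K\subset Z(B)$.

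Every triple $(k,k',t_k-t_{k'})$ with $k,k'\in K$ satisfies the first condition in \eqref{trans}. If it violates the second, then $|\nu_k-\nu_{k'}|\lessapprox N^{1/4}$. Since $p=2\nu\zeta$, also $|p_k-p_{k'}|\lessapprox N^{5/4}$. By \eqref{lamp}, $|\lambda_k-\lambda_{k'}|\lessapprox N^{1/4}$. In the quadratic case $|q_k-q_{k'}|\lessapprox N^{1/4}$ as well, while in the linear case
\[
\big||q_k|-|q_{k'}|\big|\le|p_k-p_{k'}|^{1/2}\lessapprox N^{5/8}.
\]
By Lemma \ref{lem:cell}, for each $k$ there are $\lessapprox N^{7/8}$ such levels $k'$. This is less than half of $\#K$.

There are thus at least $\frac12N^{1.8}$ transversal resonances at the point considered. By \eqref{mean}, such points fill a fraction $\lessapprox N^{-0.03}$ of $B$. Summing over $B$ proves the lemma. \hfill$\Box$

\appendix
\section{A Nash--Moser theorem under sublinear separation}\label{app}

Fix $\alpha$ and $N_0$, and let $\Omega(N_0)$ be defined by \eqref{Omega}. Let $D$ be the diagonal operator with entries $1+|\ell|+\nu_j$. Then $\|u\|_s:=\|D^su\|_{L^2}$ is a norm on $H^s(\T^n\times M)$.

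\begin{theorem}\label{thm:NM}
For all $s,\varrho>0$ and all sufficiently small $\e$, there are a Borel set $\cC\subset\Omega(N_0)$ with $\meas(\Omega(N_0)\setminus\cC)\le\varrho$ and a Lipschitz family of real solutions $u(\omega)\in H^s$, $\omega\in\cC$, of \eqref{F} with $\|u(\omega)\|_s\le\varrho$.
\end{theorem}

\subsection{The linearized operator}

Fix the constants
\[
\beta:=\frac1{100(3n+12)},\qquad\tau:=\frac{n+2}\beta,\qquad\beta_1:=\frac{\beta\delta}2,\qquad S\in\mathbb N\ \text{ with }\ \beta_1S\ge2\tau+2n+5 .
\]
For a real potential $V(\varphi,x)$ and $\theta\in\R$ let
\[
L(\theta):=-(\theta+\omega\cdot\ell)^2+A_\alpha+b+V,
\]
acting on $v=\sum_\ell v_\ell(x)e^{\im\ell\cdot\varphi}$. Let $L_R(\theta)$ be its self-adjoint compression to $|\ell|\le R$. The compression of $L(\theta)$ to $|\ell-\ell_0|\le R$ is a translate of $L_R(\theta+\omega\cdot\ell_0)$. We give the inverse of a non invertible operator infinite norm, and put
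\[
B_R:=\{|\theta|\le R^{1.05}:\ \|L_R(\theta)^{-1}\|>2R^\tau\}.
\]

For $c\in\Z$ let $\Pi_c$ be the spectral projector of $Q$ on $[c,c+1)$. In this appendix a \emph{site} is a point $z=(\ell,c)\in\Z^{n+1}$. On operators from the range of $\Pi_{c'}$ to the range of $\Pi_c$, the map $\ad_Q=[Q,\cdot\,]$ differs from multiplication by $c-c'$ by a map of norm at most $1$. Hence every operator $W$ satisfies
\begin{equation}\label{ad}
\|\Pi_cW\Pi_{c'}\|\le(|c-c'|-1)^{-h}\|\ad_Q^hW\|,\qquad|c-c'|\ge2 .
\end{equation}
The iterated commutators of $Q$ with a function are bounded in terms of finitely many derivatives of that function. So there is an integer $s_1\ge s+n+4$ such that the blocks of multiplication by $V$ satisfy
\begin{equation}\label{blocks}
\|V_z^{z'}\|\le C_1\|V\|_{s_1}(1+|z-z'|)^{-S-n-2}.
\end{equation}
We always assume $\|V\|_{s_1}\le1$. Put $\Theta:=2C_1(1+\|b\|_{s_1})\sum_z(1+|z|)^{-n-2}$. The site $(\ell,c)$ is \emph{singular} if $|(\theta+\omega\cdot\ell)^2-\nu_j^2|<\Theta$ for some level with $q_j\in[c,c+1)$. Otherwise it is \emph{regular}.

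For $v\in L^2$ set
\[
a(z):=\|\Pi_cv_\ell\|_{L^2},\qquad[v]_{z,r}:=\sup_{z'}\,(1+|z-z'|/r)^{-S}a(z').
\]
By \eqref{blocks} and the choice of $\Theta$,
\begin{equation}\label{reg}
a(z)\le\tfrac12[v]_{z,1}\qquad\text{if $z=(\ell,c)$ is regular and }(L(\theta)v)_\ell=0 .
\end{equation}

\begin{definition}[Good scale]
The scale $R$ is \emph{good} for $(\omega,V)$ if the following holds. Whenever $|\theta|\le R^{1.05}$, $\theta\notin B_R$, and $v\in L^2$ satisfies $(L(\theta)v)_\ell=0$ for all $|\ell|\le R$, one has
\[
a(z_0)\le R^{-\tau-n-3}[v]_{z_0,R}\qquad\text{for every site }z_0=(0,c).
\]
\end{definition}

\begin{lemma}\label{lem:init}
A given scale $R\ge1$ is good if $\|V\|_{s_1}$ is small enough, depending on $R$.
\end{lemma}

\begin{proof}
If $|\theta|\le R^{1.05}$, $\theta\notin B_R$ and $\|V\|_{L^\infty}\le R^{-\tau}/4$, then $G:=(A-\theta^2)^{-1}$ has norm at most $4R^\tau$. Since $\ad_QA=\ad_Qb$, we have $\|\ad_Q^hG\|\le C(h,R)$. The equation at $\ell=0$ reads $v_0=-G(Vv)_0$. By \eqref{ad} and \eqref{blocks}, $a(z_0)\le C(R)\|V\|_{s_1}[v]_{z_0,1}$.
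\end{proof}

\begin{lemma}\label{lem:decay}
Let $1\le r\le\rho\le R$ and $|z_1-z_0|\le R$. If $a(z)\le\frac12[v]_{z,r}$ for all $|z-z_1|\le\rho$, then $a(z_1)\le(3r/\rho)^S[v]_{z_0,R}$.
\end{lemma}

\begin{proof}
For $|z-z_1|\le\rho$, the triangle inequality gives $(1+|z-z_1|/r)^{-S}a(z)\le\frac12[v]_{z_1,r}$. Thus the finite supremum $[v]_{z_1,r}\ge a(z_1)$ may be taken over $|z-z_1|>\rho$ only. For these sites $1+|z-z_0|/R\le(3r/\rho)(1+|z-z_1|/r)$.
\end{proof}

\begin{proposition}[Multiscale step]\label{prop:ms}
Let $\omega\in\Omega(N_0)$, let $R$ be sufficiently large (independently of $\omega$ and $V$), and let $R^\beta\le r\le R^{2\beta}$. If $r$ is good and $B_r$ is covered by $r^{n+8}$ intervals of length $r^{-\tau}$, then $R$ is good.
\end{proposition}

\begin{proof}
Let $\theta,v,z_0$ be as in the definition. Write $x(z):=\theta+\omega\cdot\ell$, and put $\rho:=r^{1.02}$ and $\Gamma_0:=R^{\beta_1}$. Note that $\Gamma_0\le\rho/r$. A site with $|z-z_0|\le R/2$ is called \emph{low} if $|x(z)|\le\frac12r^{1.05}$, and \emph{high} otherwise. It is \emph{unsafe} in the following two cases, and \emph{safe} otherwise:
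\begin{itemize}
\item it is low and lies within distance $\rho$ of a singular site $z'$ with $x(z')\in B_r$;
\item it is high and lies within distance $\Gamma_0$ of a singular site.
\end{itemize}

\noindent\underline{Safe sites.} We claim that
\begin{equation}\label{safe}
a(z_1)\le(3/\Gamma_0)^S[v]_{z_0,R}\qquad\text{for every safe site }z_1 .
\end{equation}
If $z_1$ is high, this follows from \eqref{reg} and Lemma \ref{lem:decay}, with $(1,\Gamma_0)$ in place of $(r,\rho)$. If $z_1$ is low, each $z$ with $|z-z_1|\le\rho$ has $|x(z)|\le r^{1.05}$, and either $z$ is regular or $x(z)\notin B_r$. Then $a(z)\le\frac12[v]_{z,r}$, by \eqref{reg} or because $r$ is good. Lemma \ref{lem:decay} applies again.

\smallskip
\noindent\underline{Low unsafe sites.} By \eqref{Omega}, the numbers $\theta+\omega\cdot\ell$ with $|\ell|\le R$ are more than $R^{-n-2}\ge r^{-\tau}$ apart. So at most $r^{n+8}$ of them lie in $B_r$. Each gives at most $Cr^{1.05}$ singular sites, since $|q_j|\le C\nu_j$. Hence there are at most $r^{3n+12}\le R^{0.02}$ low unsafe sites.

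\smallskip
\noindent\underline{High unsafe sites.} Consider a sequence of high unsafe sites with steps at most $\Gamma_0$. Replace each of them by a singular site within distance $\Gamma_0$, and choose a level responsible for its being singular. The new sites have $|x|\ge r$ and steps at most $3\Gamma_0$. Thus $x$ has constant sign along the sequence. Changing the signs of $\theta$ and $\ell$ if necessary, we take it positive.

Let $N$ be the power of two such that $N\le x<2N$ at the first site. Then $r/2\le N\le2R^{1.05}$. For large $R$ we have $N\ge N_0$, $3\Gamma_0+1\le N^\delta$ and $2\Theta\le N^\delta$. As long as $x$ stays in $[N/2,3N]$, the sequence is therefore an $N$-chain. By \eqref{diam} it never leaves this range. Hence the original sequence has diameter at most $CR^{0.966}$.

\smallskip
\noindent\underline{Conclusion.} Let $X_0$ consist of $z_0$ and of the unsafe sites that can be reached from $z_0$ through unsafe sites, by steps of length at most $\Gamma_0$. Using paths of distinct sites, the last two paragraphs show that $X_0$ lies within distance $CR^{0.986}\le R/8$ of $z_0$. Let $X$ be the $\Gamma_0/2$-neighbourhood of $X_0$, and let $1_X$ be the corresponding projector.

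Let $z\in X$ and $z'\notin X$. If $|z-z'|\le\Gamma_0/4$, both sites lie outside $X_0$ and within distance $\Gamma_0$ of it, so both are safe. If $|z-z'|>\Gamma_0/4$, we bound $a(z)$ and $a(z')$ by $(2+|z-z'|/R)^S[v]_{z_0,R}$. In either case
\[
(1+|z-z'|)^{-S}\max\big(a(z),a(z')\big)\le(9/\Gamma_0)^S[v]_{z_0,R}.
\]
The function $L_R(\theta)1_Xv$ is the restriction of $[b+V,1_X]v$ to $|\ell|\le R$. Since $\theta\notin B_R$ and $\#X\le R^{n+1}$, estimate \eqref{blocks} gives
\[
a(z_0)\le\|1_Xv\|_0\le CR^{\tau+n+1}\Gamma_0^{-S}[v]_{z_0,R}\le R^{-\tau-n-3}[v]_{z_0,R}.\qedhere
\]
\end{proof}

For a family $u(\omega)$, let $\|u\|_s^{\lip}$ be the sum of $\sup_\omega\|u\|_s$ and of the Lipschitz constant of $u$ in $H^s$.

\begin{lemma}[Measure estimate]\label{lem:meas}
Let $V(\omega)$ be defined on a Borel subset of $[1,2]^n$, with $\|V\|_{s_1}^{\lip}$ smaller than a constant independent of $R$. For $R$ large, outside a set of $\omega$ of measure at most $2/R$, one has:
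\begin{itemize}
\item[(a)] for every real $V'$ with $\|V'-V(\omega)\|_{L^\infty}\le R^{-\tau}/4$, the set $B_R$ associated with $V'$ is covered by $R^{n+8}$ intervals of length $R^{-\tau}$;
\item[(b)] $\|L_R(\omega\cdot\ell_0)^{-1}\|\le R^\tau$ for all $|\ell_0|\le R$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $(\omega,\theta)=t(\bar\omega,\bar\theta)$ with $t=\omega_1\in[1,2]$. Fix $\bar\omega$ and $|\bar\theta|\le2R^{1.05}$. The operator $t^{-2}L_R(\theta)$ is the compression of $-(\bar\theta+\bar\omega\cdot\ell)^2+t^{-2}(A+V)$. Since $A\ge a_0$ and $V$ is small in the Lipschitz norm, it decreases by at least $a_0(t'-t)/8$ between two admissible values $t<t'$. By the min-max principle, so does each of its ordered eigenvalues. By Weyl's law, only the first $CR^{n+2.1}$ of them can be smaller than $1$. Hence
\[
\meas\{t:\ \|L_R(\theta)^{-1}\|>R^\tau\}\le R^{n+3-\tau}.
\]
Taking $\bar\theta=\bar\omega\cdot\ell_0$ and summing over $\ell_0$ gives (b) outside a set of measure $1/R$.

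Next integrate in $(\bar\omega,\bar\theta)$ and apply Chebyshev's inequality. Outside another set of measure $1/R$, the set $\mathcal B:=\{|\theta|\le2R^{1.05}:\|L_R(\theta)^{-1}\|>R^\tau\}$ has measure at most $R^{n+6-\tau}$. Since $\|\partial_\theta L_R\|\le CR^{1.05}$, the interval of radius $R^{-\tau-2}$ around any point of the set $B_R$ of $V'$ lies in $\mathcal B$. So a maximal $2R^{-\tau-2}$-separated subset of $B_R$ has at most $R^{n+8}$ points. This gives (a).
\end{proof}

\subsection{The iteration}

Fix
\[
\tau_1:=\tau+n+1,\quad\tau_2:=2\tau+n+6,\quad\sigma:=2s_1+\tau_1+\tau_2+2,\quad\gamma:=\frac1{2(\sigma+\tau_1)},
\]
and an integer $s_2\ge2(\sigma+\tau_1+4)/\gamma$. Define $\|u\|_{p,R}$ like $\|u\|_p^{\lip}$, but with the Lipschitz constant multiplied by $R^{-\tau_2}$. Let $\mathsf S_R$ be the projector on $|\ell|\le R$, $\nu_j\le R$. We write $L:=L(0)$.

\begin{lemma}[Approximate inverse]\label{lem:inv}
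Let $R$ be large, $\|V\|_{s_1}^{\lip}\le1$ and $\|V\|_{s_2}^{\lip}\le R^{s_2-s_1}$. Assume that, for each $\omega$, the scale $R$ is good and Lemma \ref{lem:meas}(b) holds. Then there is a linear operator $T$, preserving real functions, such that for every family $h=\mathsf S_Rh$
\[
\|Th\|_{p,R}\le R^{p+\tau_1}\|h\|_{0,R}\quad(0\le p\le s_2),\qquad\|LTh-h\|_{0,R}\le R^{-1}\|h\|_{0,R}.
\]
\end{lemma}

\begin{proof}
Let $G_{\ell_0}$ be the inverse of the compression of $L$ to the box $|\ell-\ell_0|\le R$, extended by zero outside the box. Put
\[
Th:=\sum_{|\ell_0|\le R}G_{\ell_0}\big(h_{\ell_0}e^{\im\ell_0\cdot\varphi}\big).
\]
This operator commutes with complex conjugation.

Let $\tn g:=\|(1+D/R)^{s_2}g\|_0$. The tame product estimate gives
\[
\tn{Wg}\le C\big(\|W\|_{s_1}+R^{s_1-s_2}\|W\|_{s_2}\big)\tn g .
\]
Let $g=G_{\ell_0}h'$ with $h'\in H^{s_2}$. By elliptic regularity $\tn g$ is finite. On the modes of the box with $\nu_j\ge8nR$ we have $\nu_j^2-(\omega\cdot\ell)^2\ge R^2$. So these modes contribute at most $R^{-2}(\tn{h'}+C\tn g)$ to $\tn g$. The other modes contribute at most $C\|g\|_0$. Thus $G_{\ell_0}$ has norm at most $CR^\tau$ for $\tn\cdot$. By the resolvent identity its Lipschitz constant is at most $CR^{2\tau+2}$.

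Since $\|g\|_p\le R^p\tn g$ for $p\le s_2$, the first estimate follows. It also follows that $LT\mathsf S_R$ has Lipschitz constant at most $CR^{2\tau+n+4}=CR^{\tau_2-2}$ on $L^2$. It remains to prove $\|LTh-h\|_0\le CR^{-2}\|h\|_0$ for fixed $\omega$.

Let $h'=h_{\ell_0}e^{\im\ell_0\cdot\varphi}$ and $g=G_{\ell_0}h'$. Then $Lg-h'$ is the part of $Vg$ outside the box. Let $\phi\in L^2$ be supported outside the box, and put $v:=\phi-G_{\ell_0}V\phi$. Then $Lv$ vanishes in the box, $\|v\|_0\le CR^\tau\|\phi\|_0$, and
\[
\langle Lg-h',\phi\rangle=\langle h',G_{\ell_0}V\phi\rangle=-\langle h_{\ell_0},v_{\ell_0}\rangle .
\]
Since $R$ is good and $|\omega\cdot\ell_0|\le R^{1.05}$,
\[
\|v_{\ell_0}\|_{L^2}^2\le R^{-2(\tau+n+3)}\sum_c[v]^2_{(\ell_0,c),R}\le CR^{1-2(\tau+n+3)}\|v\|_0^2 .
\]
Hence $\|Lg-h'\|_0\le CR^{-n-2}\|h\|_0$. Summing over $\ell_0$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NM}]
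Choose $k_0\in\mathbb N$ with $\beta\le(1+\gamma)^{-k_0}\le2\beta$, and put $R_k:=R_0^{(1+\gamma)^k}$ for $k\ge-k_0$. We take $R_0$ large, and then $\e$ small.

We construct real functions $u_k$ on decreasing sets $\cC_k$. Start with $\cC_{-k_0}:=\Omega(N_0)$, and set $u_k:=0$ for $k\le0$. Given $u_k$, put $V_k:=-\e\,\partial_uf(\cdot,u_k)$. Let $\cC_{k+1}\subset\cC_k$ be the set provided by Lemma \ref{lem:meas} for $V_k$ at the scale $R_{k+1}$. We prove by induction on $k\ge0$ that, on $\cC_k$,
\begin{equation}\label{ind}
\|u_k-u_{k-1}\|_{p,R_k}\le R_k^{p-\sigma}\quad(0\le p\le s_2),\qquad\|\mathcal F(u_k)\|_{0,R_{k+1}}\le R_{k+1}^{-\sigma-\tau_1}.
\end{equation}
For $k=0$ this holds because $\e$ is small. Assume it up to $k$. Then
\begin{equation}\label{uk}
\|u_k\|_{s_1}^{\lip}\le\sum_{i\ge1}R_i^{-2}\le\min(1,\varrho),\qquad\|u_k\|_{s_2}^{\lip}\le R_k^{s_2-s_1}.
\end{equation}
Moser's composition estimates give
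\[
\|V_k\|_{s_1}^{\lip}\le C\e,\qquad\|V_k\|_{s_2}^{\lip}\le C\e R_k^{s_2-s_1},\qquad\|\mathcal F(u_k)\|_{s_2-2}^{\lip}\le CR_k^{s_2}.
\]
For $-k_0<i\le k+1$ we also have $\|V_k-V_{i-1}\|_{L^\infty}\le C\e\sum_{i'\ge i}R_{i'}^{s_1-\sigma}\le R_i^{-\tau}/4$.

Let $\omega\in\cC_{k+1}$. By Lemma \ref{lem:meas}(a), the sets $B_{R_i}$ of the potential $V_k$ have the covering property required in Proposition \ref{prop:ms}, for all these $i$. The scales $R_i$ with $i\le0$ are good for $V_k$ by Lemma \ref{lem:init}. Applying Proposition \ref{prop:ms} with $R=R_i$ and $r=R_{i-k_0}$, for $i=1,\dots,k+1$ in turn, we find that $R_{k+1}$ is good for $V_k$.

Put $R:=R_{k+1}$, and let $T$ be given by Lemma \ref{lem:inv}. Define
\[
h:=-\mathsf S_R\mathcal F(u_k),\qquad u_{k+1}:=u_k+Th .
\]
The first estimate in \eqref{ind} for $k+1$ follows from that lemma. For the second, write
\[
\mathcal F(u_{k+1})=(1-\mathsf S_R)\mathcal F(u_k)+(LTh-h)+\mathcal Q,
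\]
where $\mathcal Q$ is the quadratic Taylor remainder. In the norm $\|\cdot\|_{0,R}$ the three terms are bounded respectively by
\[
CR^2(R_k/R)^{s_2}\le CR^{2-\gamma s_2/2},\qquad R^{-\sigma-\tau_1-1},\qquad CR^{2s_1-2\sigma}.
\]
By the choice of $s_2$ and $\sigma$, their sum is at most $R^{-\sigma-\tau_1-1/2}=R_{k+2}^{-\sigma-\tau_1}$. Since $\|\cdot\|_{0,R_{k+2}}\le\|\cdot\|_{0,R}$, the induction is complete.

Let $\cC:=\bigcap_k\cC_k$. The measure removed is at most $\sum_{k>-k_0}2/R_k\le\varrho$. On $\cC$ the sequence $u_k$ converges in $\|\cdot\|_{s_1}^{\lip}$. By \eqref{ind} and \eqref{uk}, its limit solves \eqref{F} and has norm at most $\varrho$.
\end{proof}

\end{document}
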